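\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimm}{dim_M}
\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\id}{id}

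\begin{document}

\title{Random self-affine sets and measures with arbitrary distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dimension formula for random self-affine measures in $\R^d$ that allows general contracting matrices, arbitrary overlaps, and singular or discrete randomness. Every such measure is exact-dimensional, and its dimension is obtained by truncating the Ledrappier--Young entropies of its expectation at the entropy of the cascade. For irreducible systems without a common fixed point, these entropies are maximal as soon as the distribution of the maps is not carried by a countable set. We deduce the almost sure dimension of the corresponding sets, which answers a question of B\'ar\'any, K\"aenm\"aki, and Rams. We also extend the exact overlaps theorems for self-similar sets on the line and for self-affine sponges to random systems with arbitrary distributions.
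\end{abstract}

\maketitle

\section{Introduction and results}

A tuple $(f_1,\dots,f_N)$ of invertible affine contractions of $\R^d$ determines a unique non-empty compact set $X=\bigcup_i f_i(X)$, called its \emph{self-affine set} \cite{Hut}. Write $A_g$ for the linear part of an affine map $g$ and $\alpha_1\ge\dots\ge\alpha_d$ for the singular values of $A_g$. The \emph{singular value function} is
\[
 \varphi^s(g)=\begin{cases}\alpha_1\cdots\alpha_{\lfloor s\rfloor}\,\alpha_{\lceil s\rceil}^{\,s-\lfloor s\rfloor},&0\le s\le d,\\ |\det A_g|^{s/d},&s>d,\end{cases}
\]
and the \emph{affinity dimension} is the value of $s$ for which $\sum\varphi^s(f_{i_1}\cdots f_{i_n})$ has zero exponential growth rate. Falconer \cite{F88} showed that it is an upper bound for the dimension of $X$. For sufficiently strong contractions and almost all translations, he showed that the dimension is the minimum of this number and $d$.

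Much is now known about individual systems as well. The planar theory is due to B\'ar\'any, Hochman, and Rapaport \cite{BHR} and to Hochman and Rapaport \cite{HR}. Li, Pan, and Zhang \cite{LPZ} obtained the expected dimension in every $\R^d$ for Zariski dense linear parts under the strong open set condition. On the line, OpenAI \cite{OpenAI} and Kittle and Kogler \cite{KK} proved that only exact overlaps can lower the dimension. Rapaport \cite{Rap} extended this to \emph{sponges}, that is, to diagonal linear parts.

In a \emph{random} self-affine set, the tuple of maps is sampled afresh inside every cylinder. Separated random similarities were treated by Falconer \cite{F86}, Graf \cite{Graf}, and Mauldin and Williams \cite{MW}, and constructions on a grid by Gatzouras and Lalley \cite{GL} and Barral and Feng \cite{BF2}. Smooth randomness can take the place of separation. This was shown by Jordan, Pollicott, and Simon \cite{JPS} for random translations and by Koivusalo \cite{Koi} for random similarities. For random non-conformal linear parts, B\'ar\'any, K\"aenm\"aki, and Rams \cite{BKR} proved the following theorem, in which $s_0$ is the random counterpart of the affinity dimension, defined in \eqref{eq:pressure} below.

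\begin{theorem}[\cite{BKR}]\label{thm:BKR}
Let $f_i(x)=t_i+A_i(x-t_i)$, where the points $t_i$ are deterministic and do not all agree in any coordinate. Let the $A_i$ be random diagonal matrices whose entries are bounded away from $0$ and $1$ in modulus, different coordinates being independent. Suppose that, in every coordinate, the distribution of the logarithm of the entry of some $A_i$ has a convolution power with a continuous density. Then almost surely $\dimh X=\dimm X=\min\{d,s_0\}$, and $X$ has positive Lebesgue measure if $s_0>d$.
\end{theorem}

They ask whether this extends to non-diagonal matrices, and point out that their transversality estimate and their random measure are then unavailable, even in the plane. A more basic question is how much randomness is needed, and what happens when there is too little of it.

For measures, exact-dimensionality and the Ledrappier--Young formula in the deterministic case are due to Feng and Hu \cite{FH}, B\'ar\'any and K\"aenm\"aki \cite{BK}, and Feng \cite{Feng}. Falconer and Jin \cite{FJ} proved exact-dimensionality for cascades on deterministic self-similar sets. Barral and Feng \cite{BF1,BF2} computed the dimensions of cascades on grids and of their projections. They discovered that the answer involves the minimum of the entropy of the cascade and an entropy of its expectation.

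We show that this principle governs all random self-affine measures. We then prove that randomness need not be smooth to prevent a dimension drop: in the irreducible case it suffices that it is not discrete. Together these results give the dimension of random self-affine sets without any transversality estimate.

\subsection{Preliminaries}\label{sec:prelim}
Let $d\ge1$. Fix a compact set $\CC$ of contractions in the group $\Aff_d$ of invertible affine maps, and a closed ball $K$ about the origin with $g(K)\subset K$ for all $g\in\CC$. A \emph{random iterated function system} is a random tuple $\Phi=(f_i)_{i\in\JJ}$ with $\JJ\subset\{1,\dots,N\}$, $f_i\in\CC$, and $\E\#\JJ>1$. The joint distribution of $\JJ$ and the maps is arbitrary.

Attach an independent copy $(f_i^{\iii})_{i\in\JJ^\iii}$ of $\Phi$ to every finite word $\iii$ over $\{1,\dots,N\}$. Let $\TT_n$ be the set of words $\iii=i_1\cdots i_n$ with $i_k\in\JJ^{\iii|_{k-1}}$ for all $k$, and put $f_\iii=f_{i_1}^{\iii|_0}\cdots f_{i_n}^{\iii|_{n-1}}$. The \emph{random self-affine set} and its \emph{intensity} are
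\[
 X=\bigcap_{n}\bigcup_{\iii\in\TT_n}f_\iii(K),\qquad \Lambda=\E\sum_{i\in\JJ}\delta_{f_i}.
\]
Let $s_0>0$ be the zero of the strictly decreasing function
\begin{equation}\label{eq:pressure}
 P(s)=\lim_{n\to\infty}\frac1n\log\E\sum_{\iii\in\TT_n}\varphi^s(f_\iii)=\lim_{n\to\infty}\frac1n\log\int\varphi^s\dd\Lambda^{*n}.
\end{equation}

Next let $W_1,\dots,W_N\ge0$ be bounded random weights that vanish outside $\JJ$ and may depend on $\Phi$ in any way. Assume that
\[
 \E\sum_iW_i=1\qquad\text{and}\qquad h=-\E\sum_iW_i\log W_i>0.
\]
We copy the weights along with the maps, and write $W_\iii$ for the product of the weights along $\iii$. The weak limit $\mu=\lim_n\sum_{\iii\in\TT_n}W_\iii\delta_{f_\iii(0)}$ exists almost surely and has expected mass one \cite{KP,Lyons}. We call it a \emph{random self-affine measure} with \emph{entropy} $h$ and \emph{step distribution}
\[
 \theta=\E\sum_iW_i\delta_{f_i}.
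\]
Its expectation $\nu=\E\mu$ is the unique probability measure with $\nu=\int g\nu\dd\theta(g)$, where $g\nu$ denotes the push-forward. A measure is \emph{exact-dimensional} if its local dimension exists and is constant almost everywhere, and we denote this constant by $\dim$.

The following quantities depend only on $\theta$. Let $(g_n)_{n\in\mathbb Z}$ be independent with distribution $\theta$. Put $g_{k,l}=g_{k+1}\cdots g_l$ and let $A_{k,l}$ be its linear part. The point $x_k=\lim_lg_{k,l}(0)$ has distribution $\nu$ and is independent of $(g_n)_{n\le k}$. Let $-\chi_1>\dots>-\chi_p$ be the distinct Lyapunov exponents, with multiplicities $d_1,\dots,d_p$, and set $L_j=\sum_{i\le j}d_i\chi_i$. We use the conventions $1/\chi_0=\infty$ and $1/\chi_{p+1}=0$. The Oseledets flag is given by $V_0=\R^d$ and
\[
 V_j=\Bigl\{v:\limsup_{n\to\infty}\tfrac1n\log|A_{-n,0}v|<-\chi_j\Bigr\}.
\]
Let $\pi_V$ be the orthogonal projection with kernel $V$, and let $D(\eta\|\eta')=\int\log\frac{\mathrm d\eta}{\mathrm d\eta'}\dd\eta$. The \emph{Ledrappier--Young entropies} are
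\[
 h_j=\E\,D(\pi_{V_j}g_1\nu\,\|\,\pi_{V_j}\nu).
\]
Thus $h_0=0$, and $h_p$ is the \emph{Furstenberg entropy} $h_F(\theta)=\int D(g\nu\|\nu)\dd\theta(g)$. Finally, put $\lambda_s(\theta)=\lim_n\frac1n\E\log\varphi^s(g_{0,n})$. The \emph{Lyapunov dimension} is
\begin{equation}\label{eq:lyap}
 \diml(\theta,h)=\max\{s\in[0,d]:h+\lambda_s(\theta)\ge0\}=\sum_{j=1}^p\min\{h,L_j\}\Bigl(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Bigr).
\end{equation}

We need two non-degeneracy conditions for a finite measure $\theta$ on $\CC$. Let $G_\theta$ be the Zariski closure of the group generated by $\spt\theta$. We say that $\theta$ satisfies the \emph{translation condition} if $G_\theta$ contains all translations. A linear subspace $V$ is \emph{invariant} if the linear parts of $G_\theta$ preserve it, and in that case $\theta$ induces a measure $\theta_V$ on the affine maps of $\R^d/V$. A measure is \emph{discrete} if it is carried by a countable set. We say that $\theta$ has \emph{no discrete quotient} if $\theta_V$ is not discrete for any invariant $V\ne\R^d$. If the linear parts act irreducibly, these conditions say only that the maps have no common fixed point and that $\theta$ is not discrete; see Lemma~\ref{lem:translation}.

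\subsection{Main results and examples}
The first theorem has no hypotheses beyond the setting just described.

\begin{theorem}\label{thm:measure}
If $\mu$ is a random self-affine measure, then almost surely on $\{\mu\ne0\}$ it is exact-dimensional and
\[
 \dim\mu=\sum_{j=1}^p\min\{h,h_j\}\Bigl(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Bigr).
\]
If $h>h_F(\theta)$, then $\mu\ll\nu$ almost surely.
\end{theorem}

In particular, the dependence between sibling maps has no effect on the dimension. For similarities the formula reads $\dim\mu=\min\{h/\chi_1,\dim\nu\}$. If $d=1$ and $\theta$ is finitely supported with random walk entropy $h_{RW}$, then \cite{OpenAI,KK} turn this into $\dim\mu=\min\{1,h/\chi_1,h_{RW}/\chi_1\}$.

The second theorem evaluates the entropies $h_j$ for non-discrete distributions.

\begin{theorem}\label{thm:full}
If $\theta$ satisfies the translation condition and has no discrete quotient, then $h_j=L_j$ for all $j$. Consequently $\dim\nu=d$, and $\dim\mu=\diml(\theta,h)$ almost surely on $\{\mu\ne0\}$.
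\end{theorem}

It follows that the attractor of an uncountable compact family of invertible affine contractions has dimension $d$, provided that the linear parts act irreducibly and there is no common fixed point. Indeed, such a family is the support of a non-discrete probability measure. The case $d=1$ is Conjecture~1 of Hochman \cite{Hoch}.

To state the result for sets, we say that a diagonal system has \emph{distinct diagonal entries} if, for all $j\ne k$, the $j$th and $k$th entries have different moduli on a set of positive $\Lambda$-measure. It has \emph{no exact overlaps} in coordinate $k$ if almost surely, for every $n$, the $k$th coordinates of the maps $f_\iii$, $\iii\in\TT_n$, are pairwise distinct. A system satisfies the \emph{strong open set condition} if there is an open set $U$ with $\PP(X\cap U\ne\emptyset)>0$ such that the sets $f_i(U)$, $i\in\JJ$, are almost surely disjoint subsets of $U$.

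\begin{theorem}\label{thm:set}
Let $X\subset\R^d$ be a random self-affine set satisfying one of the following.
\begin{enumerate}
\item The intensity satisfies the translation condition and has no discrete quotient. In particular, it suffices that the linear parts act irreducibly, the maps have no common fixed point, and $\Lambda$ is not discrete.
\item The system is diagonal with distinct diagonal entries, there is no common fixed point in any coordinate, and there are no exact overlaps in those coordinates in which $\Lambda$ is discrete.
\item The linear parts generate a Zariski dense subgroup of $\GL_d(\R)$ and the strong open set condition holds.
\end{enumerate}
Then, almost surely on $\{X\ne\emptyset\}$,
\[
 \dimh X=\dimm X=\min\{d,s_0\}.
\]
\end{theorem}

Case (1) answers the question of \cite{BKR} on the dimension for general matrices. Case (2) contains both the dimension formula of Theorem~\ref{thm:BKR} and the main theorem of \cite{Rap}. For $d=1$ it says that a random self-similar set without a common fixed point has the expected dimension, unless its intensity is discrete \emph{and} exact overlaps occur with positive probability. Case (3) extends the main theorem of \cite{LPZ} to arbitrary distributions.

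\begin{example}
Let $A_1,\dots,A_N$ be invertible contractions acting irreducibly, and let $t_1,\dots,t_N$ be points that are not all equal. Put $f_i(x)=t_i+A_i(x-t_i)$ for $i\ge2$, and $f_1(x)=t_1+\alpha A_1(x-t_1)$ with a random $\alpha\in[\frac12,1]$. Case (1) applies whenever the distribution of $\alpha$ is not discrete, even if its support has dimension zero. One random scalar per cylinder thus suffices in every dimension, and the other maps may even coincide.
\end{example}

\begin{example}
Take the deterministic maps $\lambda x\pm1$ with random weights of mean $\frac12$. Then $\nu$ is the Bernoulli convolution $\nu_\lambda$, and $\dim\mu=\min\{h/\log\lambda^{-1},\dim\nu_\lambda\}$. If $\lambda^{-1}$ is the golden ratio, then $\dim\nu_\lambda<1$. The cascade inherits this drop precisely when $h>\dim\nu_\lambda\cdot\log\lambda^{-1}$.
\end{example}

\begin{example}
The translation condition cannot be omitted. Take five independent maps $(x,y)\mapsto(\frac x4+b,\frac y{16}+\frac{bx}2+b^2)$ with $b$ uniform on $[0,1]$. There is no discrete quotient and $s_0>1$, but $X$ lies in the parabola $y=x^2$.
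\end{example}

\subsection{Further discussion}
Theorem~\ref{thm:measure} comes from comparing $\mu(B(x,r))$ with the expected contributions of the ancestors of $x$. This requires a refined Ledrappier--Young formula for $\nu$, which we prove directly. The resulting formula for $\dim\nu$ is due to Feng \cite{Feng} when $\theta$ is finitely supported. See \cite{BRH,Muk} for related results on general stationary measures.

Theorem~\ref{thm:full} rests on the separability of $L^1(\nu)$. Almost every $g\nu$ is absolutely continuous with respect to $\nu$, so among uncountably many maps there are two for which these measures are almost equal. Hence $\nu$ is almost invariant, in total variation, under a small affine motion. We show that this forces $\nu$ to be almost uniform at one scale, and that one scale is enough.

The recent theorems of \cite{Rap,LPZ} are used only for the discrete parts of cases (2) and (3) of Theorem~\ref{thm:set}. Two matters are not settled here. We do not evaluate the $h_j$ for general discrete distributions, which is a problem about deterministic systems. We also do not show that $s_0>d$ implies positive Lebesgue measure in this generality. The last claim of Theorem~\ref{thm:measure} yields positive measure only when $\nu$ is known to be absolutely continuous.

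\section{Dimension of random measures}

In this section we prove Theorem~\ref{thm:measure}. We first study $\nu$ and then pass to $\mu$.

\subsection{The expected measure}
Let $V_j(n)$ be the subspace $V_j$ of the sequence shifted by $n$. It is a function of $(g_k)_{k\le n}$. The two-sided theorem of Oseledets \cite[Chapters 3 and 4]{Arnold} provides complements $U_j(n)$ such that $A_{k,l}$ maps $U_j(l)$ to $U_j(k)$ and $V_j(l)$ to $V_j(k)$. Almost surely, as $n\to\infty$, the angle between $U_j(n)$ and $V_j(n)$ is $e^{o(n)}$ and
\begin{equation}\label{eq:osel}
 \|A_{0,n}|_{V_j(n)}\|\le e^{-n\chi_{j+1}+o(n)},\qquad \|A_{0,n}^{-1}|_{U_j(0)}\|\le e^{n\chi_j+o(n)}.
\end{equation}

We write $I$ for mutual information and $H$ for Shannon or differential entropy. Note that $h_j=I(g_1;\pi_{V_j}x_0\mid V_j)$. If $Y$ is a random vector independent of $(g_1,x_0)$ and $V$ is fixed, then
\begin{equation}\label{eq:lsc}
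 I(g_1;\pi_V(x_0+Y))\le I(g_1;\pi_Vx_0),\quad\text{with convergence as $Y\to0$ in probability.}
\end{equation}
This follows from the data processing inequality and the lower semicontinuity of mutual information.

\begin{lemma}\label{lem:bounds}
The entropies $h_j$ are finite, and $0\le h_j-h_{j-1}\le d_j\chi_j$ for $1\le j\le p$.
\end{lemma}

\begin{proof}
Monotonicity in $j$ is data processing. Let $Z$ be an independent standard Gaussian vector and put $h_j(r)=I(g_1;\pi_{V_j}(x_0+rZ)\mid V_j)$. By \eqref{eq:lsc} and Fatou's lemma, $h_j(r)\to h_j$ as $r\downarrow0$.

Freeze $(g_n)_{n\le1}$ and let $x$ have distribution $\nu$. Write $H_n(Y)$ for the conditional differential entropy of $\pi_{V_j(n)}Y$ given $\pi_{V_{j-1}(n)}Y$. Let $\Delta$ be the absolute determinant of the map $V_{j-1}(1)/V_j(1)\to V_{j-1}(0)/V_j(0)$ induced by $A=A_{0,1}$, so that $\E\log\Delta=-d_j\chi_j$. The chain rule and a change of variables give
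\begin{align*}
 h_j(r)-h_{j-1}(r)&=\E\bigl(H_0(x+rZ)-H_0(Ax+rZ)\bigr)\\
 &=\E\bigl(H_0(x+rZ)-H_1(x+rA^{-1}Z)-\log\Delta\bigr).
\end{align*}
Since $\|A\|<1$, the vector $A^{-1}Z$ is distributed as the sum of $Z$ and an independent Gaussian vector. Hence $H_1(x+rA^{-1}Z)\ge H_1(x+rZ)$. By stationarity, $h_j(r)-h_{j-1}(r)\le d_j\chi_j$. Let $r\downarrow0$ and use induction on $j$.
\end{proof}

The next elementary estimate takes the place of differentiation theorems, which fail for ellipsoids of unbounded eccentricity. We write $\|\eta\|$ for the total variation norm.

\begin{lemma}\label{lem:ratio}
If $E\subset\R^d$ is a closed convex symmetric neighbourhood of the origin, $L\ge1$, and $\eta,\eta'$ are finite Borel measures, then
\[
 \int\frac{\eta'(x+LE)}{\eta(x+E)}\dd\eta(x)\le(5L)^d\|\eta'\|.
\]
\end{lemma}

\begin{proof}
The integral equals $\int\int_{y+LE}\eta(x+E)^{-1}\dd\eta(x)\dd\eta'(y)$. Since $E$ is the unit ball of a seminorm, $y+LE$ is covered by at most $(4L+1)^d$ translates $Q$ of $\frac12E$. If $x\in Q$, then $Q\subset x+E$. Each $Q$ therefore contributes at most $1$ to the inner integral.
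\end{proof}

We apply the lemma conditionally, with $\eta$ the conditional distribution of a random point. We combine it with the following consequence of the Borel--Cantelli lemma: if $R_t\ge0$, $t\in\N$, have polynomially bounded expectations, then $R_t\le e^{o(t)}$ almost surely.

For $t\in\N$ and $k\ge0$, let
\[
 B_t=B(0,e^{-t}),\qquad m_k(t)=(g_{0,k}\nu)(x_0+B_t).
\]
There is an integer $C_0$ such that $m_k(t)=1$ for $k\ge C_0t$. Let $F\colon[0,\infty)\to[0,\infty)$ be the continuous function that vanishes on $[1/\chi_1,\infty)$ and has slope $-h_j$ on $(1/\chi_{j+1},1/\chi_j)$.

\begin{proposition}\label{prop:annealed}
Almost surely, $-\frac1t\log m_{\lfloor\tau t\rfloor}(t)\to F(\tau)$ uniformly in $\tau\ge0$. In particular, $\nu$ is exact-dimensional and
\begin{equation}\label{eq:LY}
 \dim\nu=\sum_{j=1}^ph_j\Bigl(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Bigr).
\end{equation}
\end{proposition}

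\begin{proof}
Given $(g_n)_{n\le l}$, the point $x_0$ has distribution $g_{0,l}\nu$. Lemma~\ref{lem:ratio} therefore shows that $\E(m_k(t)/m_l(t))\le5^d$ for $k\le l$. Hence almost surely
\begin{equation}\label{eq:monotone}
 \max_{k\le l\le C_0t}m_k(t)/m_l(t)\le e^{o(t)}.
\end{equation}
Fix rational numbers $0\le a<b$ and put $k=\lfloor at\rfloor$, $l=\lfloor bt\rfloor$. We claim that almost surely
\begin{align}
 \limsup_{t\to\infty}\frac1t\log\frac{m_l(t)}{m_k(t)}&\le(b-a)h_j\qquad\text{if $a>1/\chi_{j+1}$ or $j=p$},\label{eq:upper}\\
 \liminf_{t\to\infty}\frac1t\log\frac{m_l(t)}{m_k(t)}&\ge(b-a)h_j\qquad\text{if $j\ge1$ and $b<1/\chi_j$}.\label{eq:lower}
\end{align}
Suppose this is known, and let $\tau<C_0$ be rational. Divide $[\tau,C_0]$ into intervals with rational endpoints, so that those containing a point $1/\chi_j$, $1\le j\le p$, are short. On the short intervals use \eqref{eq:monotone}, and \eqref{eq:upper} with $j=p$. On the others the upper and lower estimates match. This gives convergence at $\tau$, and \eqref{eq:monotone} makes the convergence uniform.

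To prove the claim, put $E=A_{0,k}^{-1}B_t$, so that $m_k(t)=\nu(x_k+E)$ and $m_l(t)=(g_{k,l}\nu)(x_k+E)$.

\emph{Proof of \eqref{eq:upper}.} Let $V=V_j(k)$ and $E'=t^{-1}E+V$. Almost surely $E'\cap2K\subset E$ for large $t$. This is clear if $j=p$. Otherwise write $y\in E'\cap2K$ as $u+v$ with $u\in U_j(k)$ and $v\in V$. Then $|v|\le e^{o(t)}$, so $|A_{0,k}v|=o(e^{-t})$ by \eqref{eq:osel}. The vector $A_{0,k}u$ is the projection of $A_{0,k}y\in t^{-1}B_t+V_j(0)$ to $U_j(0)$ along $V_j(0)$, so it is also $o(e^{-t})$. Thus $y\in E$. It follows that, for large $t$,
\[
 \frac{m_l(t)}{m_k(t)}\le R(x_k),\qquad\text{where}\quad R(y)=\frac{(g_{k,l}\nu)(y+tE')}{\nu(y+E')}.
\]
Since $h_j<\infty$, the following derivatives exist almost surely, and the chain rule gives
\begin{equation}\label{eq:cocycle}
 \rho:=\frac{\mathrm d\pi_Vg_{k,l}\nu}{\mathrm d\pi_V\nu}(\pi_Vx_k)=\prod_{n=k}^{l-1}\frac{\mathrm d\pi_{V_j(n)}g_{n+1}\nu}{\mathrm d\pi_{V_j(n)}\nu}(\pi_{V_j(n)}x_n).
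\end{equation}
The logarithms of the factors form an ergodic stationary sequence with mean $h_j$. Hence $\rho=e^{(l-k)h_j+o(t)}$. Now condition on $(g_n)_{n\le l}$. The point $x_k$ then has distribution $g_{k,l}\nu$, and $R(y)$ depends only on $\pi_Vy$. Therefore $\E(R(x_k)/\rho)\le\E\int R\dd\nu\le(5t)^d$ by Lemma~\ref{lem:ratio}, and \eqref{eq:upper} follows.

\emph{Proof of \eqref{eq:lower}.} Let $\eps>0$ and $\omega=(V_j,\pi_{V_j}x_0)$. Since $g_1$ is independent of $V_j$, we have $h_j=I(g_1;\omega)$. The Donsker--Varadhan formula for relative entropy gives a continuous compactly supported function $u_0$ with
\[
 \E u_0(g_1,\omega)-\log\E\int e^{u_0(g,\omega)}\dd\theta(g)>h_j-\eps.
\]
Put $u(g,\omega)=u_0(g,\omega)-\log\int e^{u_0(g',\omega)}\dd\theta(g')$. This function is bounded and uniformly continuous. It satisfies $\int e^{u(g,\omega)}\dd\theta(g)=1$ for every value of $\omega$, and $\E u(g_1,\omega)>h_j-\eps$ by Jensen's inequality. Define
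\[
 S(y)=\sum_{n=k}^{l-1}u\bigl(g_{n+1},V_j(n),\pi_{V_j(n)}g_{k,n}^{-1}y\bigr).
\]
Integrating out $g_l,\dots,g_{k+1}$ in turn shows that $\E e^{S(y)}=1$ for every $y$. Apply Lemma~\ref{lem:ratio} conditionally on $(g_n)_{n\le l}$, with $\eta=g_{k,l}\nu$ and $\eta'=e^S\nu$. We get, almost surely,
\begin{equation}\label{eq:predict}
 \int_{x_k+E}e^{S}\dd\nu\le e^{o(t)}m_l(t).
\end{equation}
If $y\in x_k+E$ and $k\le n<l$, then $g_{k,n}^{-1}y-x_n\in A_{0,n}^{-1}B_t$. By \eqref{eq:osel} and $b\chi_j<1$, the distance of this vector from $V_j(n)$ tends to zero uniformly in $y$ and $n$. By uniform continuity and the ergodic theorem,
\[
 S(y)=S(x_k)+o(t)\ge(l-k)(h_j-\eps)-o(t)
\]
uniformly on $x_k+E$. Insert this into \eqref{eq:predict} and let $\eps\downarrow0$.
\end{proof}

\subsection{The random measure}
We recall the spinal decomposition of a cascade; see \cite{KP,Lyons}. Let $\mu^\jjj$ be the copy of $\mu$ built from the subtree rooted at $\jjj$, so that $\mu=\sum_{\jjj\in\TT_k}W_\jjj f_\jjj\mu^\jjj$. The measure $\tilde\mu$ on infinite words with $\tilde\mu([\jjj])=W_\jjj\|\mu^\jjj\|$ projects to $\mu$ under $\iii\mapsto\lim_nf_{\iii|_n}(0)$.

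Let $\QQ$ be the probability measure $\mathrm d\tilde\mu(\iii)\dd\PP$ on pairs consisting of a realization and an infinite word $\iii$. The \emph{$k$th step} consists of the letter $i_k$ together with all maps and weights attached to $\iii|_{k-1}$. Under $\QQ$ the steps are independent, each with distribution $W_i\dd\PP$. Given the $\sigma$-algebra $\mathcal S$ generated by all steps, the subtrees branching off $\iii$ have their original distribution.

In particular, the maps $g_k=f_{i_k}^{\iii|_{k-1}}$ are independent with distribution $\theta$, and $\iii$ projects to $x_0$. Thus Proposition~\ref{prop:annealed} applies under $\QQ$. By the law of large numbers, $w_k=W_{\iii|_k}=e^{-kh+o(k)}$. The $\QQ$-distribution of $\|\mu^{\iii|_k}\|$ does not depend on $k$, and so $\tilde\mu(\{\iii\})=0$ almost surely.

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
It suffices to compute the local dimension of $\mu$ at $x_0$, $\QQ$-almost surely. We have $\mu\ge w_k\,g_{0,k}\mu^{\iii|_k}$. By Lemma~\ref{lem:ratio},
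\[
 \E_\QQ\frac{m_k(t)}{(g_{0,k}\mu^{\iii|_k})(x_0+B_t)}=\E\sum_{\jjj\in\TT_k}W_\jjj\int\frac{(f_\jjj\nu)(y+B_t)}{(f_\jjj\mu^\jjj)(y+B_t)}\dd f_\jjj\mu^\jjj(y)\le5^d.
\]
Hence, almost surely,
\begin{equation}\label{eq:masslow}
 \mu(x_0+B_t)\ge e^{-o(t)}\max_{k\le C_0t}w_km_k(t).
\end{equation}

Decomposing $\tilde\mu$ according to the first letter at which a word differs from $\iii$, we obtain
\begin{equation}\label{eq:spine}
 \E_\QQ(\mu\mid\mathcal S)=\sum_{k\ge1}w_{k-1}\eta_k,\qquad \eta_k=\sum_{i\ne i_k}W_i^{\iii|_{k-1}}\,g_{0,k-1}f_i^{\iii|_{k-1}}\nu.
\end{equation}
The measures $\eta_k$ have uniformly bounded mass, and $\eta_k$ is determined by the first $k$ steps. Given these steps, $x_0$ has distribution $g_{0,k}\nu$. Lemma~\ref{lem:ratio} thus shows that $\sum_kk^{-2}\eta_k(x_0+B_t)/m_k(t)$ has bounded expectation. Moreover, the ratio of $\mu(x_0+B_t)$ to its conditional expectation given $\mathcal S$ has expectation at most one. Therefore, almost surely,
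\begin{equation}\label{eq:massup}
 \mu(x_0+B_t)\le e^{o(t)}\sup_{k\ge1}k^2w_{k-1}m_k(t).
\end{equation}
By \eqref{eq:masslow}, \eqref{eq:massup}, and Proposition~\ref{prop:annealed}, the local dimension exists and equals $\min_{\tau\ge0}(h\tau+F(\tau))$. Since $-F'$ is non-increasing, this minimum is $\int_0^\infty\min\{h,-F'(\tau)\}\dd\tau$, which is the stated value.

Suppose now that $h>h_p$. By \eqref{eq:cocycle} with $j=p$, we have $\rho_k=\frac{\mathrm dg_{0,k}\nu}{\mathrm d\nu}(x_0)=e^{kh_p+o(k)}$. Thus $T=\sup_kk^2w_{k-1}\rho_k$ is finite and $\mathcal S$-measurable. Conditioning on the first $k$ steps gives
\[
 \E_\QQ\frac{\eta_k(x_0+B_t)}{\rho_k\,\nu(x_0+B_t)}\le\E_\QQ\int\frac{\eta_k(y+B_t)}{\nu(y+B_t)}\dd\nu(y)\le5^d\,\E_\QQ\|\eta_k\|.
\]
By \eqref{eq:spine}, the expectation of $\mu(x_0+B_t)/(T\nu(x_0+B_t))$ is then bounded in $t$. Fatou's lemma shows that, almost surely, the lower derivative of $\mu$ with respect to $\nu$ is finite $\mu$-almost everywhere. Hence $\mu\ll\nu$ by \cite[Theorem 2.12]{Mattila}.
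\end{proof}

\section{Lower bounds for the Furstenberg entropy}

We treat non-discrete distributions first, and then finitely supported diagonal ones. We use the standard fact that the Zariski closure of a semigroup of invertible matrices is a group.

\subsection{Non-discrete distributions}
We begin with a criterion for the translation condition.

\begin{lemma}\label{lem:translation}
If the linear parts of $G_\theta$ act completely reducibly and $G_\theta$ preserves no proper affine subspace, then the translation condition holds. This applies to irreducible systems without a common fixed point. It also applies to diagonal systems with distinct diagonal entries and no common fixed point in any coordinate.
\end{lemma}

\begin{proof}
The unipotent radical of $G_\theta$ acts trivially in every completely reducible representation. It therefore consists of the translations by an invariant subspace $T$. It has a reductive complement \cite{Mostow}, which acts completely reducibly on $\R^d\oplus\R$ and hence fixes a point $y\in\R^d$. Then $G_\theta$ preserves $y+T$, so $T=\R^d$. For the last claim, note that the invariant subspaces of such a diagonal system are the coordinate subspaces.
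\end{proof}

If $\theta_V$ and $\theta_{V'}$ are discrete, then so is $\theta_{V\cap V'}$. Hence there is a smallest invariant subspace $S$ for which $\theta_S$ is discrete.

\begin{proposition}\label{prop:flat}
If a probability measure $\theta$ on $\CC$ satisfies the translation condition, then
\[
 h_F(\theta)\ge h_F(\theta_S)-\int\log|\det(A_g|_S)|\dd\theta(g).
\]
\end{proposition}

\begin{proof}
We may assume that $n=\dim S\ge1$. Write $G=G_\theta$. The semigroup $\Gamma=\{\gamma\in G:\gamma\nu\ll\nu\}$ has full $\theta$-measure, because $h_F(\theta)<\infty$ by Lemma~\ref{lem:bounds}. It is therefore Zariski dense in $G$.

For an affine vector field $\xi\colon\R^d\to\R^d$ and $g\in G$, put $g^*\xi=A_g^{-1}\,\xi\circ g$. Then $g^{-1}(\id+\xi)g=\id+g^*\xi$ and $g^*\gamma^*=(\gamma g)^*$. By Zariski density there is a finite set $\Gamma_0\subset\Gamma$, containing the identity, such that $\{\gamma^*:\gamma\in\Gamma_0\}$ is a basis of the linear span of $\{g^*:g\in G\}$.

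Fix $0<\eps<1$. Below, $C$ denotes constants that do not depend on $\eps$.

\emph{Step 1: almost invariance.} Let $V\subsetneq S$ be invariant. Since $\theta_S$ is discrete and $\theta_V$ is not, $\Gamma\cap\CC$ contains uncountably many maps that agree modulo $S$ and are pairwise different modulo $V$. Associate with each such $g$ the point $(g,(g\gamma\nu)_{\gamma\in\Gamma_0})$ of the separable space $\CC\times L^1(\nu)^{\Gamma_0}$. We can find two different maps $g,g'$ in this family whose associated points are as close as we wish.

The field $\xi_V=g^{-1}g'-\id$ takes its values in $S$, but not all of them in $V$. For $\gamma\in\Gamma_0$, the field $\xi=\gamma^*\xi_V$ satisfies $\id+\xi=(g\gamma)^{-1}g'\gamma$. We may thus arrange that
\begin{equation}\label{eq:almost}
 \sup_K|\xi|\le\eps\qquad\text{and}\qquad\|(\id+\xi)\nu-\nu\|=\|g'\gamma\nu-g\gamma\nu\|\le\eps.
\end{equation}
Do this first for $V=\{0\}$, and then repeatedly for the smallest invariant subspace containing the values of the fields found so far. After at most $d$ rounds this subspace is $S$. Let $\Xi$ be the list of all the fields $\gamma^*\xi_V$ obtained. It has at most $d\,\#\Gamma_0$ entries.

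\emph{Step 2: an adapted scale.} Put $\Sigma(y)=\sum_{\xi\in\Xi}\xi(y)\xi(y)^\top$. For $g\in G$ and $\gamma\in\Gamma_0$, the operator $g^*\gamma^*$ is a linear combination of the basis elements. The coefficients are continuous in $g$ and independent of $\eps$. The Cauchy--Schwarz inequality gives, as quadratic forms,
\[
 A_g^{-1}\Sigma(gy)A_g^{-\top}=\sum_{\xi\in\Xi}(g^*\xi)(y)(g^*\xi)(y)^\top\le C(g)\Sigma(y),
\]
where $C(g)$ is locally bounded. Apply this first to translations, and then to $g\in\spt\theta$ with $y=0$. Writing $K'=K+B(0,1)$, we obtain
\begin{equation}\label{eq:comparable}
 C^{-1}\Sigma(0)\le\Sigma(y)\le C\Sigma(0),\qquad A_g^{-1}\Sigma(0)A_g^{-\top}\le C_1\Sigma(0)
\end{equation}
for $y\in K'$ and $g\in\spt\theta$, with $C_1\ge1$ independent of $\eps$. Thus the range of $\Sigma(0)$ is invariant and contains the values of all fields in $\Xi$. It therefore equals $S$.

Choose an isomorphism $M\colon\R^n\to S$ with $MM^\top=\eps^{-1}\Sigma(0)$, and define $\hat\xi$ by $\xi=\sqrt\eps\,M\hat\xi$. By \eqref{eq:comparable}, the eigenvalues of $\hat\Sigma=\sum_\xi\hat\xi\hat\xi^\top$ lie in $[C^{-1},C]$ on $K'$. The affine maps $\hat\xi$ are therefore bounded by $C$ on $K'$, and hence also $C$-Lipschitz. For a unit vector $e\in\R^n$, the functions $c_\xi=\hat\xi^\top\hat\Sigma^{-1}e$ are bounded by $C$ and $C$-Lipschitz on $K'$, and
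\begin{equation}\label{eq:span}
 \sum_{\xi\in\Xi}c_\xi(y)\hat\xi(y)=e.
\end{equation}

\emph{Step 3: small Fisher information.} Let $x$ have distribution $\nu$, and let $Z$ be an independent standard Gaussian vector in $\R^n$. For a Borel function $u\colon\R^d\to[-1,1]$, put $f(y)=\E u(y+MZ)$. The function $z\mapsto f(y+Mz)$ has second derivatives bounded by $C$, and its gradient at the origin is $Df(y)=\E(Z\,u(y+MZ))$. Hence, for $y\in K$,
\[
 f(y+\xi(y))-f(y)=\sqrt\eps\,\langle Df(y),\hat\xi(y)\rangle+O(\eps).
\]
Apply \eqref{eq:almost} to the test function $c_\xi f$ and use the Lipschitz bound for $c_\xi$. This gives
\[
 \Bigl|\int c_\xi(y)\bigl(f(y+\xi(y))-f(y)\bigr)\dd\nu(y)\Bigr|\le C\eps.
\]
Summing over $\xi$ and using \eqref{eq:span}, we find that
\[
 |\E(\langle Z,e\rangle u(x+MZ))|=\Bigl|\int\langle Df,e\rangle\dd\nu\Bigr|\le C\sqrt\eps.
\]
As $u$ and $e$ are arbitrary, $\zeta=\E(Z\mid x+MZ)$ satisfies $\E|\zeta|\le C\sqrt\eps$. Consequently
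\begin{equation}\label{eq:fisher}
 \E|\zeta|^2\le(\E|\zeta|\,\E|Z|^3)^{1/2}\le C\eps^{1/4}.
\end{equation}
Given $\pi_Sx$, the vector $x+MZ$ has a density on the fibre $x+S$. In the coordinates given by $M$, the logarithmic gradient of this density at $x+MZ$ is $-\zeta$. Thus \eqref{eq:fisher} bounds its mean Fisher information.

\emph{Step 4: conclusion.} For an isomorphism $M'\colon\R^n\to S$, let $\mathcal H(M')$ be the differential entropy of $x+M'Z$ along $S$, conditional on $\pi_Sx$. Adding independent noise does not decrease entropy, so \eqref{eq:comparable} gives $\mathcal H(A_g^{-1}M)\le\mathcal H(\sqrt{C_1}M)$ for $g\in\spt\theta$.

By de Bruijn's identity, the derivative of $v\mapsto\mathcal H(\sqrt vM)$ is one half of the mean Fisher information, which is non-increasing in $v$; see \cite{Stam}. Hence \eqref{eq:fisher} yields $\mathcal H(A_g^{-1}M)\le\mathcal H(M)+C\eps^{1/4}$. Since $\pi_Sx_0$ is a function of $x_0+MZ$, data processing and the chain rule now give
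\begin{align*}
 h_F(\theta)&\ge I(g_1;\pi_Sx_0)+I(g_1;x_0+MZ\mid\pi_Sx_0)\\
 &=h_F(\theta_S)+\mathcal H(M)-\int\bigl(\mathcal H(A_g^{-1}M)+\log|\det(A_g|_S)|\bigr)\dd\theta(g)\\
 &\ge h_F(\theta_S)-\int\log|\det(A_g|_S)|\dd\theta(g)-C\eps^{1/4}.
\end{align*}
Letting $\eps\downarrow0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Here $S=\R^d$, so Proposition~\ref{prop:flat} gives $h_p\ge L_p$. By Lemma~\ref{lem:bounds}, this forces $h_j=L_j$ for every $j$. The remaining claims follow from \eqref{eq:LY}, \eqref{eq:lyap}, and Theorem~\ref{thm:measure}.
\end{proof}

\subsection{Finitely supported diagonal distributions}
The support of the intensity may have exact overlaps even if no realization has any. We therefore need a variant of the theorem of Rapaport that allows overlaps. It follows quickly from two estimates in \cite{Rap}, which build on \cite{OpenAI}.

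For a diagonal distribution $\theta$ and a set $J$ of coordinates, let $\theta^J$ be the induced distribution on the affine maps of $\R^J$.

\begin{lemma}\label{lem:diagonal}
Let $\theta$ be finitely supported on maps with a common diagonal linear part $A$, whose entries are positive and distinct. Let $h>0$ and suppose that $H((\theta^{\{k\}})^{*n})\ge nh$ for all $k$ and $n$. Then $h_F(\theta)\ge\min\{h,-\log\det A\}$.
\end{lemma}

\begin{proof}
If $\dim\nu=d$, then $h_F(\theta)=-\log\det A$ by \eqref{eq:LY} and Lemma~\ref{lem:bounds}. Otherwise pass to a minimal set of coordinates on which the projection of $\nu$ does not have full dimension. This does not increase $h_F$. We may thus assume that $\dim\nu<d$ and that all proper coordinate projections have full dimension, and we must show that $h_F=h_F(\theta)\ge h$.

Let $\nu_n$ be the distribution of $g_{0,n}(0)$, let $F_n$ be its support, and let $qF_n$ be the $q$-fold sumset of $F_n$. Let $U$ be uniform on $[0,1]^d$. For a positive diagonal matrix $r$, put $H(\eta;r)=H(Y+rU)-H(rU)$, where $Y$ has distribution $\eta$ and is independent of $U$.

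In \cite[\S2.5, \S2.7, Definition 3.1]{Rap} one finds diagonal matrices $r_l$ with $A^l\le r_l\le2A^l$, partitions $\mathcal E_n$ into boxes with sides comparable to the entries of $A^n$, and numbers $c_l(\nu_n)\ge0$, called Bernoulli contents, with the following properties. Under our assumptions on $\nu$, \cite[Proposition 3.2]{Rap} gives $\delta>0$ and $m\in\N$ such that, for all $l\ge0$ and $n\ge1$,
\begin{equation}\label{eq:R1}
 \delta c_{l+m}(\nu_n)\le I_{l+m}-I_l,\qquad\text{where}\quad I_l=H(\nu;r_l)-H(A^n\nu;r_l).
\end{equation}
By \cite[Theorem 3.4]{Rap}, there is $M\in\N$ such that, for all $q,n\ge1$,
\begin{equation}\label{eq:R2}
 q\bigl(H(\nu_n)-H(\nu_n,\mathcal E_n)\bigr)\le\log\#(qF_n)+Mq^3\sum_{l\ge n-M}c_l(\nu_n).
\end{equation}
Neither result assumes the absence of exact overlaps.

We have
\[
 I_l=I(g_{0,n};x_0+r_lU)=\sum_{i=0}^{n-1}I(g_1;x_0+A^{-i}r_lU).
\]
By \eqref{eq:lsc}, each summand lies in $[0,h_F]$ and tends to $h_F$ as $l-i\to\infty$. Hence $I_l=nh_F+o(n)$ uniformly in $l\ge n-M-m$. Summing \eqref{eq:R1} over these $l$ and telescoping shows that the sum in \eqref{eq:R2} is $o(n)$.

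The point $x_0+r_nU$ determines the $\mathcal E_n$-cell of $g_{0,n}(0)$ up to boundedly many choices, so $H(\nu_n,\mathcal E_n)\le I_n+O(1)$. Also $\#(qF_n)\le(q+1)^{n\#\spt\theta}$, because a sum of $q$ elements is determined by how often each map is used at each position. Since $H(\nu_n)\ge nh$, dividing \eqref{eq:R2} by $qn$ and letting $n\to\infty$ gives $h-h_F\le q^{-1}\#\spt\theta\,\log(q+1)$. Let $q\to\infty$.
\end{proof}

\section{Dimension of random self-affine sets}

We now prove Theorem~\ref{thm:set}. The upper bound is the usual covering argument. For the lower bound we apply Theorem~\ref{thm:measure} to suitable subsystems.

\subsection{Dimension upper bound}

\begin{proposition}\label{prop:ub}
Every random self-affine set satisfies $\udimm X\le\min\{d,s_0\}$ almost surely.
\end{proposition}

\begin{proof}
Let $s_0<s<d$ and $l=\lceil s\rceil$. Since $P(s)<0$, the sum $T=\sum_n\sum_{\iii\in\TT_n}\varphi^s(f_\iii)$ is almost surely finite. Given $0<r<1$, stop each branch at the first word $\iii$ for which the singular value $\alpha_l$ of $f_\iii$ is at most $r$. Then $\alpha_l$ is comparable to $r$, and $f_\iii(K)$ is covered by $C\alpha_1\cdots\alpha_{l-1}\alpha_l^{1-l}\le C'r^{-s}\varphi^s(f_\iii)$ balls of radius $r$. Thus $C'Tr^{-s}$ such balls cover $X$.
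\end{proof}

\subsection{Measures on subsystems}
Call a probability measure $\theta$ \emph{admissible with entropy $h$} if it has a bounded density $w$ with respect to a finite convex combination $\Lambda'=\sum_{k\ge1}q_k\Lambda^{*k}$, and $h=-D(\theta\|\Lambda')>0$.

Let $\kappa$ be an independent integer with distribution $(q_k)$. The system $(f_\iii)_{\iii\in\TT_\kappa}$ has intensity $\Lambda'$. Its random set has the same distribution as $X$, since iterating it only cuts the branches of the original tree into blocks. With the weights $w(f_\iii)$, it defines a random self-affine measure with step distribution $\theta$ and entropy $h$. We call this weighted system the \emph{subsystem} of $\theta$.

\begin{lemma}\label{lem:reduction}
Let $0<s<d$ and let $\theta$ be admissible with entropy $h$. If $h+\lambda_s(\theta)\ge0$ and
\begin{equation}\label{eq:goal}
 h_j\ge\min\{h,L_j\}\quad\text{for all }j,
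\end{equation}
then $\dimh X\ge s$ almost surely on $\{X\ne\emptyset\}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:measure} and \eqref{eq:lyap}, the measure of the subsystem is non-zero and has dimension at least $s$ with positive probability. Hence $q=\PP(\dimh X<s)<1$. The set $X$ is a union of affine images of $\#\JJ$ independent copies of itself, so $q=\E q^{\#\JJ}$. The only solution of this equation in $[0,1)$ is the extinction probability $\PP(X=\emptyset)$.
\end{proof}

Put $\Lambda_m=\frac1m\sum_{k=1}^m\Lambda^{*k}$. Let $G^0$ be the identity component of $G=G_\Lambda$ in the Zariski topology. The semigroup generated by $\spt\Lambda$ is Zariski dense in $G$, and the finitely many cosets of $G^0$ are open in $G$. Hence there is $k_0$ such that every coset has positive $\Lambda_{k_0}$-measure.

The next lemma is a version, for intensities, of the variational principle of Morris and Sert \cite{MS}.

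\begin{lemma}\label{lem:variational}
Let $0<s<\min\{d,s_0\}$, and let $\theta'$ be a probability measure on $G^0$ with a bounded density with respect to some $\Lambda_m$. Then there is an admissible measure $\theta\ge\frac12\theta'$ on $G^0$ whose entropy satisfies $h+\lambda_s(\theta)>0$. If $\Lambda$ is discrete and $\theta'$ is finitely supported, then $\theta$ can be chosen finitely supported.
\end{lemma}

\begin{proof}
Write $\varphi^s=\|\tau_1\|^{a_1}\|\tau_2\|^{a_2}$, where $\tau_1,\tau_2$ are consecutive exterior powers of the linear part, $a_i\ge0$, and $a_1+a_2=1$. In a suitable orthonormal basis, $\tau_i$ is block triangular on $G$ with irreducible diagonal blocks. Let $\tau_i'$ be its block diagonal part, and put $\psi'=\|\tau_1'\|^{a_1}\|\tau_2'\|^{a_2}$.

Expand $\tau_i(g_1)\cdots\tau_i(g_n)$ into block diagonal and strictly triangular factors. Only terms with fewer than $\dim\tau_i$ strictly triangular factors survive. By submultiplicativity, for $g_1,\dots,g_n\in\spt\Lambda$,
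\[
 \varphi^s(g_1\cdots g_n)\le C\sum_{Q}\prod_{B}\psi'(g_B).
\]
Here $Q$ runs over the subsets of $\{1,\dots,n\}$ with at most $\dim\tau_1+\dim\tau_2$ elements, $B$ runs over the maximal intervals in the complement of $Q$, and $g_B$ is the product over $B$. There are polynomially many sets $Q$. Thus $\int\psi'\dd\Lambda^{*n}$ has exponential growth rate at least $P(s)>0$.

By appending at most $k_0$ maps we can move any coset to $G^0$, at the cost of a bounded factor in this integral. By Clifford's theorem, the restriction of $\tau_i'$ to $G^0$ is a direct sum of irreducible representations. We can therefore find $c>0$ and irreducible summands $\rho_1,\rho_2$ such that $\psi=\|\rho_1\|^{a_1}\|\rho_2\|^{a_2}\le\varphi^s$ satisfies
\[
 Z_n=\int_{G^0}\psi\dd\Lambda^{*n}\ge e^{cn}
\]
for infinitely many $n$. For these $n$, put $\theta_n=Z_n^{-1}\psi\,\Lambda^{*n}|_{G^0}$.

Let $\mathcal A_i$ be the linear span of $\rho_i(G^0)$, and put $\ell=\max_i\dim\mathcal A_i$. Fix $\eps\in(0,1)$ and an integer $q>\ell/\eps$. Choose $\gamma_1,\dots,\gamma_q\in G^0$ successively, with $\gamma_l\in\spt\Lambda^{*k_l}$ for some $k_l$, so that for $i=1,2$ the matrix $\rho_i(\gamma_l)$ avoids every proper subspace of $\mathcal A_i$ spanned by some of its predecessors. This is possible because the available elements are Zariski dense in the irreducible variety $G^0$. A proper subspace of $\mathcal A_i$ then contains at most $\ell$ of these matrices.

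For a matrix $B\ne0$ and a vector $v\ne0$, the subspace $\{a\in\mathcal A_i:Bav=0\}$ is proper, by irreducibility. Let $\beta_l$ be the normalized restriction of $\Lambda^{*k_l}$ to a small neighbourhood of $\gamma_l$ in $G^0$, and let $\beta=q^{-1}\sum_l\beta_l$. By compactness, if the neighbourhoods are small enough, there is $\delta>0$ such that
\begin{equation}\label{eq:mixing}
 \beta\{g:|B\rho_i(g)v|<\delta\|B\||v|\}\le\eps\qquad\text{for all }B,\ v,\ i.
\end{equation}

Set $\theta=\frac12\theta_n*\beta+\frac12\theta'$. Below, the implicit constants are independent of $n$, and $C$ is also independent of $\eps$. On $\spt\theta_n$ we have $\|\rho_i\|\|\rho_i^{-1}\|\le e^{Cn}$. Thus \eqref{eq:mixing} gives, for every unit vector $v$,
\[
 \int\log|\rho_i(g)v|\dd\theta(g)\ge\frac12\int\log\|\rho_i\|\dd\theta_n-C\eps n-O(1).
\]
Iterating this bound along a random product, we obtain
\[
 \lambda_s(\theta)\ge\frac12\int\log\psi\dd\theta_n-C\eps n-O(1).
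\]
For large $n$, the densities of $\theta_n*\beta$ and $\theta'$ with respect to $\Lambda_{2n}$ are at most $O(n)\psi/Z_n$ and $O(n)$, respectively. By the convexity of relative entropy,
\[
 h=-D(\theta\|\Lambda_{2n})\ge\frac12\log Z_n-\frac12\int\log\psi\dd\theta_n-O(\log n).
\]
Hence $h+\lambda_s(\theta)\ge(c/2-C\eps)n-O(\log n)$, which is positive for small $\eps$ and large $n$. Since $\lambda_s(\theta)<0$, we also have $h>0$.

If $\Lambda$ is discrete, take each $\beta_l$ to be a point mass at an atom near $\gamma_l$, and condition $\theta_n$ on a finite set carrying at least half of its mass. The same estimates hold.
\end{proof}

\begin{lemma}\label{lem:component}
Let $\theta'$ be the normalized restriction of $\Lambda_{2k_0+1}$ to $G^0$. Then $G_{\theta'}=G^0$. If $\Lambda$ has no discrete quotient, then neither has $\theta'$.
\end{lemma}

\begin{proof}
For each coset $c$, choose $t_c\in c$ and $t_c'\in c^{-1}$ in $\spt\Lambda_{k_0}$. If $g\in\spt\Lambda$, then $t_cgt'_{cg}$, $t_ct_c'$, and $t_{G^0}$ belong to $\spt\theta'$. Hence $G_{\theta'}$ contains all the elements $t_cgt_{cg}^{-1}$. By telescoping, it contains every product of elements of $\spt\Lambda$ that lies in $G^0$. These products are Zariski dense in $G^0$.

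Suppose that $V$ is $G^0$-invariant and $\theta'_V$ is discrete. By Fubini's theorem, we can choose the $t_c$ and $t_c'$ so that, for $\Lambda$-almost every $g$, all the maps $t_cgt'_{cg}$ lie in a fixed countable set modulo $V$. Together with the coset of $g$, their classes modulo $V$ determine $g$ modulo
\[
 V'=\bigcap_cA_{t_c}^{-1}V=\bigcap_{\gamma\in G}A_\gamma V.
\]
This subspace is $G$-invariant and $\Lambda_{V'}$ is discrete. Hence $V'=\R^d$, and so $V=\R^d$.
\end{proof}

\subsection{Dimension lower bound}
Fix $0<s<\min\{d,s_0\}$. By Proposition~\ref{prop:ub}, it remains to find, in each case of Theorem~\ref{thm:set}, a measure $\theta$ as in Lemma~\ref{lem:reduction}.

\begin{proof}[Proof in case \textup{(1)}]
Apply Lemma~\ref{lem:variational} with the measure $\theta'$ of Lemma~\ref{lem:component}. Then $G_\theta=G^0$. This group contains the translations, since they form a connected subgroup of $G$. As $\theta\ge\frac12\theta'$, the measure $\theta$ has no discrete quotient. Theorem~\ref{thm:full} gives $h_j=L_j$, and \eqref{eq:goal} follows.
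\end{proof}

\begin{proof}[Proof in case \textup{(2)}]
On diagonal maps, $\varphi^s$ is the maximum of $d!$ multiplicative functions, one for each ordering of the coordinates. Since $P(s)>0$, one of them, say $\psi$, satisfies $\int\psi\dd\Lambda>1$.

Let $J$ be the set of coordinates in which $\Lambda$ is discrete. Split $\Lambda$ into countably many non-zero pieces according to the map induced on $\R^J$. Keep finitely many pieces $\Lambda^{(1)},\dots,\Lambda^{(q)}$, chosen so that $z=\sum_lz_l>1$, where $z_l=\int\psi\dd\Lambda^{(l)}$. We also require that their sum still has distinct diagonal entries, has no common fixed point in any coordinate, and is not discrete in any coordinate outside $J$.

For positive even integers $n_1,\dots,n_q$ with sum $n$, let $\tilde\Lambda\le\Lambda^{*n}$ be the sum of all convolutions $\Lambda^{(l_1)}*\dots*\Lambda^{(l_n)}$ in which each index $l$ occurs $n_l$ times. By Stirling's formula,
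\[
 Z=\int\psi\dd\tilde\Lambda=\frac{n!}{n_1!\cdots n_q!}\prod_lz_l^{n_l}>1
\]
if $n$ is large and each $n_l/n$ is close to $z_l/z$. Then $\theta=Z^{-1}\psi\tilde\Lambda$ is admissible with respect to $\Lambda^{*n}$, and $h+\lambda_s(\theta)\ge h+\int\log\psi\dd\theta\ge\log Z>0$.

We can choose the $n_l$ so that $\theta$ has distinct diagonal entries. To see this, consider the logarithm of the ratio of the moduli of two entries. If it is non-constant on some piece, then it is non-constant on $\spt\theta$. Otherwise it has a value $b_l$ on the $l$th piece, the $b_l$ are not all zero, and we need only avoid the hyperplane $\sum_ln_lb_l=0$. With this choice, $\theta^J$ is finitely supported and has a common linear part with distinct positive entries. By Fubini's theorem, $\theta$ is not discrete in any coordinate outside $J$.

There is also no common fixed point in any coordinate $k$. Indeed, the supports of the pieces contain maps $g,g'$ whose $k$th coordinates do not commute. As all $n_l\ge2$, there is $\gamma$ with $\gamma gg',\gamma g'g\in\spt\theta$. The $k$th coordinates of these two maps are different and have the same slope, so their fixed points differ.

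Let $k\in J$. Then $(\theta^{\{k\}})^{*m}(\{g\})$ is the expected total weight of the words of length $m$ in the subsystem whose $k$th coordinate map is $g$. There is almost surely at most one such word. The concavity of $-x\log x$ therefore gives
\[
 H\bigl((\theta^{\{k\}})^{*m}\bigr)\ge-\E\sum_{|\iii|=m}W_\iii\log W_\iii=mh.
\]

Each $V_j$ is a deterministic coordinate subspace, so $h_j=h_F(\theta^Q)$ for a set $Q$ of coordinates. Write $\chi(Q)=-\int\log|\det A_g|\dd\theta^Q(g)$, so that $\chi(Q)=L_j$. By Lemma~\ref{lem:translation}, Proposition~\ref{prop:flat} applies to $\theta^Q$, with $S=\R^{Q\setminus J}$. Together with Lemma~\ref{lem:diagonal}, it gives
\[
 h_j\ge h_F(\theta^{Q\cap J})+\chi(Q\setminus J)\ge\min\{h,\chi(Q\cap J)\}+\chi(Q\setminus J)\ge\min\{h,L_j\}.
\]
This is \eqref{eq:goal}.
\end{proof}

For the last case we use \cite[Theorem 1.2]{LPZ}. It states that if $\theta$ is finitely supported and its linear parts generate a Zariski dense subgroup of $\GL_d(\R)$, then, with no separation assumption,
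\begin{equation}\label{eq:LPZ}
 \dim\nu=\diml(\theta,h_F(\theta)).
\end{equation}

\begin{proof}[Proof in case \textup{(3)}]
A common fixed point would be the only point of $X$. It would then lie in $U$ and in every $f_i(U)$, which is impossible since $\E\#\JJ>1$. By Lemma~\ref{lem:translation}, we thus have $G=G^0=\Aff_d$. In view of case (1), we may assume that $\Lambda$ is discrete.

The linear parts of finitely many atoms already generate a Zariski dense subgroup. Indeed, as the finite set of atoms grows, the identity component of the Zariski closure stabilizes to a connected normal subgroup of $\GL_d(\R)$. This subgroup contains a contraction, so it is either the whole group or the group of scalars. For $d\ge2$ the latter is excluded by the Jordan--Schur theorem, by which a torsion subgroup of $\mathrm{PGL}_d(\R)$ is virtually abelian.

Since $X$ meets $U$ with positive probability, some $\Lambda^{*k}$ has an atom $\gamma$ with $\gamma(K)\subset U$. Let $\theta'$ be uniform on $\gamma$ and the finitely many atoms just found. Let $\theta$ be the finitely supported measure given by Lemma~\ref{lem:variational}. Almost surely some $g_n$ with $n\ge1$ equals $\gamma$, and all the $g_n$ map $U$ into itself. Hence $\nu(U)=1$.

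Denote the maps and weights of the subsystem by $f_i$ and $W_i$. The sets $f_i(U)$ are disjoint, and $D(f_i\nu\|\nu)\ge-\log\nu(f_i(U))$. By Jensen's inequality,
\[
 h-h_F(\theta)\le\E\sum_iW_i\log\frac{\nu(f_i(U))}{W_i}\le\log\E\sum_i\nu(f_i(U))\le0.
\]
Lemma~\ref{lem:bounds} gives $h_j\le\min\{h_F(\theta),L_j\}$. Comparing \eqref{eq:LY} with \eqref{eq:LPZ} and \eqref{eq:lyap}, we see that equality holds for every $j$. Since $h_F(\theta)\ge h$, this proves \eqref{eq:goal}.
\end{proof}

Letting $s$ increase to $\min\{d,s_0\}$ along a sequence completes the proof of Theorem~\ref{thm:set}.

\end{document}
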